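\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{table}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\tr}{tr}

\title{Modular embeddings with non-abelian trace fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the five-punctured sphere groups with a modular embedding correspond bijectively to the arithmetic Fuchsian groups of signature $(0;2,2,2,2,2)$. This yields non-arithmetic lattices with a modular embedding whose trace fields are non-abelian, including a quintic field with Galois group $S_5$.
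\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide whether a non-arithmetic lattice in $\PSL_2(\R)$ with a modular embedding must have abelian trace field. We show that the field need not even be solvable.

The adjoint trace field of a lattice $\Gamma$ is the field $k=\Q(\tr^2\gamma:\gamma\in\Gamma)$. It is a commensurability invariant. Suppose that $\Gamma$ is not cocompact, that $k$ is a totally real number field, and that all traces are algebraic integers. Up to conjugation, a finite index subgroup of $\Gamma$ then has entries in $k$, and $\Gamma$ is arithmetic only if $k=\Q$. We say that $\Gamma$ has a \emph{modular embedding} if, in addition, for every embedding $\sigma:k\to\R$ there is a holomorphic or antiholomorphic self-map $\phi_\sigma$ of the upper half-plane $\HH$ such that
\begin{equation}\label{eq:modular}
\phi_\sigma(\gamma\tau)=\gamma^\sigma\phi_\sigma(\tau)
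\end{equation}
for all $\gamma$ in a finite index subgroup. For the general definition, which covers cocompact lattices, see \cite{SSW}, \cite{Kuc}. These groups uniformize algebraic curves on Hilbert modular varieties that are geodesic for the Kobayashi metric, see \cite{MV}.

Non-arithmetic examples are hard to come by. Cohen and Wolfart constructed modular embeddings for triangle groups \cite{CW}. Further examples come from Teichm\"uller curves, by work of McMullen \cite{McM1} and M\"oller \cite{Mol}. More recently, Stover \cite{Sto} obtained cocompact examples from totally geodesic curves on the ball quotients of Deraux, Parker and Paupert \cite{DPP}. In the other direction, Ricker \cite{Ric} showed that for certain quadrilateral groups a modular embedding forces arithmeticity.

The trace fields of triangle groups and of the lattices in \cite{DPP} lie in cyclotomic fields. The known Teichm\"uller curves have trace field of degree at most two or come from triangle groups, see the survey \cite{McM2}. To our knowledge, then, every non-arithmetic example found so far has a trace field that is abelian over $\Q$, and it was not known whether this is necessary.

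\begin{thm}\label{thm:main}
Let $k$ be the totally real field defined by one of the four polynomials in Table~\ref{tab:fields}. There is a non-arithmetic lattice $\Gamma\subset\PSL_2(\R)$ with adjoint trace field $k$ that has a modular embedding. The quotient $\Gamma\backslash\HH$ is a sphere with five punctures.
\end{thm}

\begin{table}[htbp]
\begin{tabular}{|l|l|c|}\hline
 & Polynomial & Galois group\\ \hline
$f_1$ & $X^3-X^2-3X+1$ & $S_3$\\
$f_2$ & $X^4-X^3-3X^2+X+1$ & dihedral of order $8$\\
$f_3$ & $X^4-X^3-4X^2+2X+3$ & $S_4$\\
$f_4$ & $X^5-3X^4-X^3+7X^2-2X-1$ & $S_5$\\ \hline
\end{tabular}
\medskip
\caption{Non-abelian trace fields.}\label{tab:fields}
\end{table}

Generators for these lattices are given in section~\ref{sec:family}. Because of their trace fields, they are not commensurable to each other, nor to any of the examples above.

\begin{cor}\label{cor:hilbert}
For each of these fields $k$, a Hilbert modular variety attached to $k$ contains an algebraic Kobayashi geodesic that lies on no proper Shimura subvariety.
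\end{cor}

Theorem~\ref{thm:main} comes out of a description of all five-punctured sphere groups with a modular embedding.

\begin{thm}\label{thm:classification}
There is an explicit bijection $\Gamma\mapsto\Lambda$ from the $\PGL_2(\R)$-conjugacy classes of lattices of signature $(0;\infty,\infty,\infty,\infty,\infty)$ to those of signature $(0;2,2,2,2,2)$. It preserves adjoint trace fields, and $\Gamma$ has a modular embedding if and only if $\Lambda$ is arithmetic. In particular, only finitely many classes of such $\Gamma$ have a modular embedding.
\end{thm}

Both groups are built from one triangular matrix $S$, the first from $S-S^T$ and the second from $S+S^T$ (sections~\ref{sec:groups} and~\ref{sec:realization}). When a Galois conjugate of $\Lambda$ is bounded, the corresponding conjugate of $\Gamma$ is one of the representations studied by Deroin and Tholozan \cite{DT}. These admit an equivariant holomorphic map for \emph{every} complex structure on the punctured sphere, so we obtain \eqref{eq:modular} without knowing the complex structure of $\Gamma\backslash\HH$ (section~\ref{sec:modular}).

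The passage between $S-S^T$ and $S+S^T$ is classical. It is suspension in Picard--Lefschetz theory, and a special case of Katz's middle convolution, see \cite{DR}. The closest earlier use of it that we know is due to Reiter \cite{Rei}. Following work of D.~V. and G.~V. Chudnovsky, he related arithmetic Lam\'e equations over $\Q$ to Heun equations with three unipotent local monodromies. The idea of treating Galois conjugates as variations of Hodge structure for all complex structures at once appears in the study of finite braid group orbits, see \cite{LLL}, \cite{BM}. There it is applied to every conjugate, whereas here one conjugate is a lattice.

We do not know whether the groups in Theorem~\ref{thm:main} are commensurable to Veech groups, so the analogous question for Teichm\"uller curves is not settled here. We use the Poincar\'e polygon theorem and the basic theory of trace fields without further comment. For the latter, see \cite{MR}.

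\section{Groups generated by five transvections or five half-turns}\label{sec:groups}

\subsection{Admissible matrices}

Let $S$ be a complex upper triangular $5\times5$ matrix with ones on the diagonal. We write $g_{ij}=g_{ji}$ for its entry in position $(i,j)$, $i<j$, and we regard
$$
B=S-S^T,\qquad G=S+S^T
$$
as bilinear forms on $\C^5$.

\begin{dfn}
The matrix $S$ is \emph{admissible} if $B$ has rank $2$ and $G$ has rank $3$.
\end{dfn}

Any Galois conjugate of an admissible matrix is admissible. Let $v_i$ and $n_i$ be the images of the $i$-th basis vector $e_i$ in $V=\C^5/\ker B$ and $W=\C^5/\ker G$, respectively. We define transvections $T_i$ of $V$ and half-turns $h_i$ of $W$ by
\begin{equation}\label{eq:generators}
T_i(v)=v-B(v_i,v)\,v_i,\qquad h_i(n)=G(n_i,n)\,n_i-n.
\end{equation}
Note that $G(n_i,n_i)=2$, so $h_i$ fixes $n_i$ and acts as $-1$ on $n_i^\perp$. For admissible $S$, we denote by $\Gamma_S\subset\SL(V)$ and $\Lambda_S\subset\mathrm{SO}(W)$ the groups generated by the $T_i$ and by the $h_i$. We also write $\Gamma_S$ for the image in $\PSL(V)$. Changing the signs of some of the $e_i$ does not affect the generators.

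\begin{lem}\label{lem:product}
\begin{enumerate}
\item If $S$ is admissible, then $T_1\cdots T_5=-1$ and $h_1\cdots h_5=1$.
\item Let $v_1,\dots,v_5$ be vectors in a symplectic plane whose transvections have product $-1$. Then $g_{ij}=B(v_i,v_j)$, $i<j$, defines an admissible matrix.
\item Let $n_1,\dots,n_5$ be vectors of norm $2$ that span a non-degenerate quadratic space of dimension $3$, and whose half-turns have product $1$. Then $g_{ij}=G(n_i,n_j)$ defines an admissible matrix.
\end{enumerate}
\end{lem}

\begin{proof}
We recall a computation of Coxeter \cite{Cox}. Let $\epsilon=\pm1$ and $A=S+\epsilon S^T$, and define $s_i(a)=a-(Aa)_i\,e_i$ for $a\in\C^5$. Put $b=s_1\cdots s_5(a)$. Since $s_i$ only changes the $i$-th coordinate,
$$
b_i=a_i-\sum_{j>i}g_{ij}b_j-(1+\epsilon)a_i-\epsilon\sum_{j<i}g_{ij}a_j .
$$
This says that $Sb=-\epsilon S^Ta$. Hence $s_1\cdots s_5=-\epsilon C$, where $C=S^{-1}S^T$.

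We have $1-C=S^{-1}B$ and $1+C=S^{-1}G$, so $C^2=1$ if and only if the ranks of $B$ and $G$ add up to $5$. For $\epsilon=-1$, the map $s_i$ induces $T_i$ on $V=\C^5/\ker(1-C)$. Therefore $T_1\cdots T_5=-1$ if and only if $C^2=1$. For $\epsilon=1$, it induces $-h_i$ on $W=\C^5/\ker(1+C)$. Therefore $h_1\cdots h_5=1$ if and only if $C^2=1$.

All three statements follow. For (2), note that the $v_i$ span the plane, since otherwise the product would be unipotent.
\end{proof}

\subsection{Adjoint trace fields}

Let $R_S$ be the ring generated by the cyclic products $g_{i_1i_2}g_{i_2i_3}\cdots g_{i_ri_1}$, where consecutive indices are distinct, and let $k_S$ be its field of fractions.

\begin{lem}\label{lem:traces}
For admissible $S$, the traces of either of the groups $\Gamma_S$, $\Lambda_S$ generate the ring $R_S$. The traces of any finite index subgroup of $\Gamma_S$ generate the field $k_S$.
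\end{lem}

\begin{proof}
The $\Z$-span of $\Gamma_S$ is the ring generated by the maps $1-T_i$, and
$$
\tr\bigl((1-T_{i_1})\cdots(1-T_{i_r})\bigr)=B(v_{i_1},v_{i_2})\cdots B(v_{i_r},v_{i_1}).
$$
The same holds for $\Lambda_S$, with $1+h_i$ and $G(n_i,n_j)$ in place of $1-T_i$ and $B(v_i,v_j)$. This gives the first claim. A finite index subgroup of $\Gamma_S$ contains all the $T_i^N$ for some $N\geq1$, and $1-T_i^N=N(1-T_i)$. This gives the second.
\end{proof}

Since $W$ is the adjoint representation of $\mathrm{SO}(W)$, it follows that $k_S$ is the adjoint trace field of both groups. We also record that
\begin{equation}\label{eq:pair}
\tr(T_iT_j)=2-g_{ij}^2 .
\end{equation}

Suppose that no $g_{1j}$ vanishes. Put $u_1=v_1$, and $u_j=g_{1j}v_j$ for $j\geq2$. All the numbers $B(u_i,u_j)$ lie in $k_S$, so every $u_j$ has coordinates in $k_S$ with respect to the basis $(u_1,u_2)$. In this basis
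\begin{equation}\label{eq:rational}
T_j(v)=v-c_j\det(u_j,v)\,u_j,\qquad c_1=g_{12}^2,\quad c_j=g_{12}^2/g_{1j}^2\quad(j\geq2).
\end{equation}
This realizes $\Gamma_S$ in $\SL_2(k_S)$. If $\sigma$ is an embedding of $\Q(g_{ij})$ in $\C$, then applying $\sigma$ to these matrices gives the corresponding realization of $\Gamma_{S^\sigma}$.

\subsection{Signature}

When $S$ is real, we take $V$ and $W$ to be real vector spaces.

\begin{lem}\label{lem:signature}
If $S$ is real and admissible, then $W$ has signature $(3,0)$ or $(1,2)$.
\end{lem}

\begin{proof}
The $n_i$ are positive vectors, so we only need to exclude signature $(2,1)$. In that case each $n_i^\perp$ contains negative vectors, so each $h_i$ exchanges the two components of the negative cone. A product of five such maps cannot be the identity.
\end{proof}

We call a real admissible matrix \emph{spherical} if $W$ has signature $(3,0)$, and \emph{hyperbolic} if it has signature $(1,2)$. By the Cauchy--Schwarz inequality and its Lorentzian version, $|g_{ij}|\leq2$ for all $i\ne j$ in the first case, and $|g_{ij}|\geq2$ for all $i\neq j$ in the second. So a single entry other than $\pm2$ determines the type.

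\section{Geometric realization}\label{sec:realization}

\subsection{The two lattices}

\begin{prop}\label{prop:octagon}
If $S$ is hyperbolic, then $\Gamma_S$ is a lattice in $\PSL_2(\R)$ whose quotient is a five-punctured sphere, and $T_1,\dots,T_5$ are standard parabolic generators. Every such lattice with standard generators arises in this way.
\end{prop}

\begin{proof}
After sign changes, the $n_i$ lie on the same sheet of the hyperboloid $G(n,n)=2$. The $h_i$ preserve this sheet, and $G(n,n')\geq2$ for any two of its points. Define
$$
m_0=n_5,\quad m_i=h_i\,m_{i-1},\qquad w_0=-v_5,\quad w_i=-T_i^{-1}w_{i-1}\qquad(1\leq i\leq4).
$$
Thus $m_i=G(m_{i-1},n_i)n_i-m_{i-1}$ and $w_i=B(w_{i-1},v_i)v_i-w_{i-1}$. Since $B(v_i,v_j)=G(n_i,n_j)$ for $i<j$, induction on $i$ gives
\begin{align}
B(w_i,v_j)&=G(m_i,n_j)>0\qquad(i<j\leq4),\label{eq:ind1}\\
B(w_i,v_5)&=G(m_i,n_5)-2(-1)^i\geq0 .\label{eq:ind2}
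\end{align}
Moreover $w_4=(T_1\cdots T_4)^{-1}w_0=-T_5w_0=-w_0$.

Consider the sequence
\begin{equation}\label{eq:sequence}
w_0,\ v_1,\ w_1,\ v_2,\ w_2,\ v_3,\ w_3,\ v_4,\ w_4=-w_0 .
\end{equation}
We have $B(w_0,\cdot)=B(\cdot,v_5)$, so by \eqref{eq:ind2} and $g_{i5}>0$, all its terms lie in the half-plane $B(w_0,\cdot)\geq0$. The form $B$ is positive on consecutive terms, because $B(v_i,w_i)=B(w_{i-1},v_i)>0$ by \eqref{eq:ind1}. Hence the arguments of these vectors, measured from $w_0$, increase strictly from $0$ to $\pi$. They define eight distinct points of $\mathbf{P}(V)=\partial\HH$ in cyclic order, which are the vertices of an ideal octagon.

For $1\le i\leq4$, the map $T_i$ sends the side $[v_i,w_i]$ to the side $[v_i,w_{i-1}]$, and reverses the boundary orientation. These maps are therefore side pairings. The vertex cycles are $\{v_1\},\dots,\{v_4\}$ and $\{w_0,\dots,w_3\}$. The cycle transformations are $T_1,\dots,T_4$ and $T_1\cdots T_4=-T_5^{-1}$, all of which are parabolic. The first claim now follows from the Poincar\'e polygon theorem.

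Conversely, a five-punctured sphere group with standard generators has an ideal octagon with such side pairings. Lift the generators to matrices $T_i$ of trace $2$. They are conjugate to one another in $\SL_2(\R)$, so they have the form \eqref{eq:generators} for real vectors $v_i$ and a suitable area form $B$. Represent the vertices by vectors with increasing arguments, as in \eqref{eq:sequence}. The map $T_i$ preserves both half-planes bounded by $\R v_i$, so $T_i^{-1}w_{i-1}$ is a negative multiple of $w_i$. It follows that $(T_1\cdots T_4)^{-1}w_0$ is a positive multiple of $-w_0$, whence $T_1\cdots T_5=-1$. Lemma~\ref{lem:product} gives a real admissible matrix. Since $T_1T_2$ is a hyperbolic element, $|g_{12}|>2$ by \eqref{eq:pair}, and the matrix is hyperbolic.
\end{proof}

\begin{prop}\label{prop:halfturns}
If $S$ is hyperbolic, then $\Lambda_S$ is a lattice of signature $(0;2,2,2,2,2)$ with standard generators $h_1,\dots,h_5$. Every such lattice with standard generators arises in this way.
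\end{prop}

\begin{proof}
The $h_i$ lie in the identity component of $\mathrm{SO}(W)$, which is $\PSL_2(\R)$. They define a representation of
$$
\Delta=\langle a_1,\dots,a_5\mid a_1^2,\dots,a_5^2,\ a_1\cdots a_5\rangle,
$$
a group with orbifold Euler characteristic $-1/2$. Let $z$ generate the center of the universal cover of $\PSL_2(\R)$, and choose lifts with $\tilde h_i^2=z$. Then $\tilde h_1\cdots\tilde h_5=z^r$ for an integer $r$. The Euler number of the representation is $\pm(r-5/2)$, so its absolute value is at least $1/2$.

On a torsion-free subgroup of finite index, equality therefore holds in the Milnor--Wood inequality $|e|\leq|\chi|$. By Goldman's theorem \cite{Gol}, a representation of a closed surface group with $|e|=|\chi|$ is discrete and faithful. As $\Delta$ has no non-trivial finite normal subgroup, the representation of $\Delta$ is discrete and faithful too. The converse follows from Lemma~\ref{lem:product}(3), where the $n_i$ span because a lattice acts irreducibly on $W$.
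\end{proof}

In particular the $h_i$ are distinct, so a hyperbolic matrix has $|g_{ij}|>2$ for all $i\neq j$.

\subsection{Change of generators}

\begin{prop}\label{prop:bijection}
The assignment $\Gamma_S\mapsto\Lambda_S$, for $S$ hyperbolic, is a bijection between the $\PGL_2(\R)$-conjugacy classes of lattices of the two signatures.
\end{prop}

\begin{proof}
In both signatures, a standard generating system determines $S$ up to sign changes of the $e_i$. The extended mapping class group of the five-pointed sphere is generated by half-twists and a reflection. So two standard systems of the same group are related, up to conjugation, by the moves
$$
(\gamma_i,\gamma_{i+1})\mapsto(\gamma_i\gamma_{i+1}\gamma_i^{-1},\gamma_i),\qquad
(\gamma_1,\dots,\gamma_5)\mapsto(\gamma_5^{-1},\dots,\gamma_1^{-1}).
$$
It suffices to check that each move has the same effect on $S$ for both groups.

Write $g=g_{i,i+1}$. The first move replaces $(v_i,v_{i+1})$ by $(v_{i+1}-gv_i,v_i)$, and $(n_i,n_{i+1})$ by $(n_{i+1}-gn_i,n_i)$. In both cases $g$ becomes $-g$, and the other entries undergo the same linear substitution. The second move replaces $g_{ij}$ by $g_{6-i,6-j}$ in both cases, since $T_i^{-1}$ is the transvection of $v_i$ for the form $-B$.
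\end{proof}

\section{Modular embeddings}\label{sec:modular}

\subsection{Spherical matrices}

We identify $\mathbf P^1(\R)$ with $\R/\pi\Z$ by taking arguments of vectors. A parabolic element $T$ has a unique lift $\tilde T:\R\to\R$ with fixed points. We call $T$ \emph{forward} if $\tilde T(t)\geq t$ for all $t$. We need the following case of the geometrization theorem of Deroin and Tholozan.

\begin{thm}[\cite{DT}]\label{thm:DT}
Let $X$ be the Riemann sphere with $n\geq3$ points removed, and let $\gamma_1,\dots,\gamma_n$ be standard generators of $\pi_1(X)$. Let $\rho:\pi_1(X)\to\PSL_2(\R)$ be a non-abelian representation. Suppose that every $\rho(\gamma_i)$ is a forward parabolic, and that
$$
\widetilde{\rho(\gamma_1)}\cdots\widetilde{\rho(\gamma_n)}(t)=t+\pi .
$$
Then there is a $\rho$-equivariant holomorphic or antiholomorphic map from the universal cover of $X$ to $\HH$.
\end{thm}

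In the language of \cite{DT}, the hypotheses say that, up to conjugation in $\PGL_2(\R)$, all peripheral elements are negative parabolics and the relative Euler class is $n-1$. In other words, $\rho$ is supra-maximal. The Euler class is computed from the product of the lifts by \cite[Theorem~12]{BIW}. Note that nothing is assumed about the position of the punctures.

\begin{lem}\label{lem:oneturn}
Let $S$ be spherical, with $0<|g_{ij}|<2$ for all $i\neq j$. Then $\gamma_i\mapsto T_i$ satisfies the hypotheses of Theorem~\ref{thm:DT}.
\end{lem}

\begin{proof}
Orient $V$ by $B$. The $v_i$ are pairwise independent, so the $T_i$ are parabolic and do not commute. They are forward because $B(v,T_iv)=B(v_i,v)^2\geq0$. Thus $t\leq\tilde T_i(t)<t+\pi$, and $\tilde T_i$ also lifts the action of the matrix $T_i$ on rays. Since $T_1\cdots T_5=-1$, the product $\tilde T_1\cdots\tilde T_5$ is the translation by $r\pi$ for some odd $r\geq1$.

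By \eqref{eq:pair}, $\tr(T_1T_2)>-2$, so $T_1T_2$ has no negative eigenvalue. The continuous function $\tilde T_1\tilde T_2(t)-t$ therefore never takes the value $\pi$. It is less than $\pi$ at a fixed point of $\tilde T_2$, hence everywhere. The same holds for $\tilde T_3\tilde T_4$. Evaluating the full product at a fixed point of $\tilde T_5$ gives $r\pi<2\pi$, so $r=1$.
\end{proof}

\subsection{The criterion}

\begin{prop}\label{prop:criterion}
For a hyperbolic matrix $S$, the following are equivalent.
\begin{enumerate}
\item $\Gamma_S$ has a modular embedding.
\item The $g_{ij}$ are algebraic integers, and $S^\sigma$ is real and spherical for every embedding $\sigma:\Q(g_{ij})\to\C$ that is not the identity on $k_S$.
\item $\Lambda_S$ is arithmetic.
\end{enumerate}
\end{prop}

\begin{proof}
(2)$\Rightarrow$(1). The field $k_S$ is totally real, and the traces are algebraic integers by Lemma~\ref{lem:traces}. Let $\sigma$ be a non-identity embedding of $k_S$, and extend it to $\Q(g_{ij})$. The entries of $S^\sigma$ above the diagonal differ from $0$ and $\pm2$, since those of $S$ do. By Lemma~\ref{lem:oneturn}, Theorem~\ref{thm:DT} applies to $X=\Gamma_S\backslash\HH$ and the representation $\gamma\mapsto\gamma^\sigma$. It gives the map $\phi_\sigma$.

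\smallskip
(1)$\Rightarrow$(2). The $g_{ij}$ are algebraic integers by \eqref{eq:pair}. Let $\sigma$ be as in (2). It is real on $k_S$, and we first show that $S^\sigma$ is real.

Suppose that $\phi:\HH\to\HH$ is holomorphic and that $\phi(\tau+b)=\phi(\tau)+b'$, with $b,b'$ real and non-zero. The mean
$$
M(t)=\frac1b\int_0^b\phi(s+it)\,ds
$$
has derivative $ib'/b$, and its imaginary part is positive for all $t>0$. Hence $b'/b>0$. For antiholomorphic $\phi$ we get $b'/b<0$.

By \eqref{eq:rational}, $T_j^N$ and its Galois conjugate are conjugate in $\SL_2(\R)$ to the translations by $-Nc_j$ and $-N\sigma(c_j)$. Applying the previous paragraph to $\phi_\sigma$ at each cusp, we find that the five ratios $\sigma(c_j)/c_j$ have the same sign. As $c_2=1$, all the $\sigma(c_j)$ are positive, so all the $\sigma(g_{1j})$ are real. Since $g_{1i}g_{ij}g_{1j}\in k_S$, all the $\sigma(g_{ij})$ are real.

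By Lemma~\ref{lem:signature}, it remains to show that $S^\sigma$ is not hyperbolic. If it were, Proposition~\ref{prop:octagon} would make $\gamma\mapsto\gamma^\sigma$ an isomorphism between two five-punctured sphere groups. Let $\Gamma'$ be a finite index subgroup on which \eqref{eq:modular} holds. Then $\phi_\sigma$ induces a non-constant holomorphic or antiholomorphic map $\Gamma'\backslash\HH\to(\Gamma')^\sigma\backslash\HH$ between surfaces of the same finite area. This map extends over the punctures, so its image has finite complement. By the Schwarz--Pick lemma and the equality of areas, $\phi_\sigma$ is an isometry. Hence $\sigma$ fixes $\tr^2\gamma$ for all $\gamma\in\Gamma'$. These numbers generate $k_S$, which is a contradiction.

\smallskip
(2)$\Leftrightarrow$(3). By Takeuchi's criterion \cite{Tak1}, a lattice is arithmetic if and only if its adjoint traces are algebraic integers, and form a bounded set under every non-identity embedding of the adjoint trace field in $\C$. By Lemma~\ref{lem:traces}, the first condition for $\Lambda_S$ is the integrality of the $g_{ij}$. The conjugate traces are those of $\Lambda_{S^\sigma}$, and they are bounded if $S^\sigma$ is real and spherical.

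Conversely, suppose they are bounded. The group $\Lambda_{S^\sigma}$ is absolutely irreducible, because $\Lambda_S$ is. By Burnside's theorem it is then relatively compact in $\mathrm{SO}_3(\C)$, so it preserves a positive definite real form of its quadratic space. The axis of each half-turn is defined over this real form, and so the two vectors of norm $2$ on it are real. Thus $S^\sigma$ is real and spherical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
The bijection is that of Proposition~\ref{prop:bijection}. It preserves adjoint trace fields by Lemma~\ref{lem:traces}, and the equivalence is Proposition~\ref{prop:criterion}. Finally, there are only finitely many conjugacy classes of arithmetic Fuchsian groups of a given signature, see \cite{Tak2}.
\end{proof}

\section{Results}\label{sec:results}

\subsection{An explicit family}\label{sec:family}

For a real number $x>2$, put
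$$
m=x^2-1,\qquad q=x^3-x^2-2x+1,\qquad y=\sqrt{\frac{x^2-3}{x-2}},
$$
and
$$
S(x)=\begin{pmatrix}
1&m&m&(x-1)y&(x-1)y\\
0&1&m&xy&(q+x-1)y\\
0&0&1&y&qy\\
0&0&0&1&x^3-3x\\
0&0&0&0&1
\end{pmatrix}.
$$

\begin{lem}\label{lem:family}
The matrix $S(x)$ is admissible and hyperbolic, and $k_{S(x)}=\Q(x)$.
\end{lem}

\begin{proof}
In $\R^2$ with the form $B=\det$, consider the vectors
$$
v_1=\sqrt m\binom10,\qquad v_2=\sqrt m\binom11,\qquad v_3=\sqrt m\binom01,
$$
$$
v_4=\frac{y}{\sqrt m}\binom{-1}{x-1},\qquad v_5=\frac{y}{\sqrt m}\binom{-q}{x-1}.
$$
Their pairwise determinants are the entries of $S(x)$. For $g_{45}$, use $q-1=x(x-2)(x+1)$. The transvection of a vector $(a,b)^T$ has matrix $\left(\begin{smallmatrix}1+ab&-a^2\\ b^2&1-ab\end{smallmatrix}\right)$. Multiplying out, and using $(x-2)y^2=m-2$, we get
$$
T_1T_2T_3=\begin{pmatrix}m^3-3m^2+m+1&m^2-2m\\2m-m^2&1-m\end{pmatrix},
$$
$$
T_4T_5=\begin{pmatrix}m-1&m^2-2m\\2m-m^2&-m^3+3m^2-m-1\end{pmatrix}.
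$$
The second matrix is minus the inverse of the first, so $S(x)$ is admissible by Lemma~\ref{lem:product}. It is hyperbolic because $g_{12}=m>2$.

A cyclic product passes between $\{1,2,3\}$ and $\{4,5\}$ an even number of times, so it lies in $\Z[x,y^2]\subset\Q(x)$. Conversely, $k_{S(x)}$ contains
$$
g_{12}^2=m^2,\quad g_{12}g_{23}g_{13}=m^3,\quad g_{34}^2=y^2,\quad g_{13}g_{34}g_{14}=my^2(x-1),
$$
and hence it contains $x$.
\end{proof}

\begin{prop}\label{prop:family}
Let $x>2$ be a totally real algebraic integer. Suppose that $x-2$ is a unit, and that all other conjugates of $x$ lie in $(-\sqrt3,\sqrt3)$. Then $\Gamma_{S(x)}$ is a lattice with adjoint trace field $\Q(x)$, and it has a modular embedding.
\end{prop}

\begin{proof}
It is a lattice with this trace field by Lemma~\ref{lem:family} and Proposition~\ref{prop:octagon}. We check condition (2) of Proposition~\ref{prop:criterion}. Since $x-2$ is a unit, $y$ is an algebraic integer, and so are all entries of $S(x)$.

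Let $\sigma$ be an embedding of $\Q(x,y)$ with $x'=\sigma(x)\neq x$. Both $x'^2-3$ and $x'-2$ are negative, so $\sigma(y)$ is real, and so is $S(x)^\sigma$. Its entry $\sigma(g_{12})=x'^2-1$ lies in $[-1,2)$. Hence $S(x)^\sigma$ is not hyperbolic, and by Lemma~\ref{lem:signature} it is spherical.
\end{proof}

\subsection{Non-abelian trace fields}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Some values of the four polynomials are listed in Table~\ref{tab:values}. The sign changes show that each has one root $x>2$, and that all its other roots lie in $(-\sqrt3,\sqrt3)$. Since $f_i(2)=-1$, the number $x-2$ is a unit. So Proposition~\ref{prop:family} applies.

\begin{table}[htbp]
\begin{tabular}{|c|cccccc|}\hline
$X$ & $-\sqrt3$ & $-1$ & $0$ & $1$ & $\sqrt3$ & $2$\\ \hline
$f_1$ & $-2$ & $2$ & $1$ & $-2$ & $-2$ & $-1$\\
$f_2$ & $1+2\sqrt3$ & $-1$ & $1$ & $-1$ & $1-2\sqrt3$ & $-1$\\
$f_3$ & $\sqrt3$ & $-1$ & $3$ & $1$ & $-\sqrt3$ & $-1$\\
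$f_4$ & $-7-4\sqrt3$ & $5$ & $-1$ & $1$ & $-7+4\sqrt3$ & $-1$\\ \hline
\end{tabular}
\medskip
\caption{Values locating the roots. Note that $4\sqrt3<7$.}\label{tab:values}
\end{table}

We now check irreducibility and compute the Galois groups.
\begin{enumerate}
\item The cubic $f_1$ has no rational root, and its discriminant $148$ is not a square. Its group is $S_3$.
\item The quartic $f_2$ is irreducible modulo $2$. Over $\Q(\sqrt5)$ it has the factor $X^2-\varphi X-1$, where $\varphi=(1+\sqrt5)/2$. The discriminant $\varphi+5$ of this factor has norm $29$, which is neither a square nor five times a square. So the group is dihedral of order $8$.
\item The quartic $f_3$ is irreducible modulo $2$. Modulo $3$ its irreducible factors are $X$ and $X^3-X^2-X-1$. Its group contains a $4$-cycle and a $3$-cycle, so it is $S_4$.
\item The quintic $f_4$ is irreducible modulo $2$, and it has the factorizations into irreducibles
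\begin{align*}
f_4&\equiv(X+1)(X^4+X^3+3X^2+4X+4)\pmod5,\\
f_4&\equiv(X+3)(X+8)(X^3+3X^2+10X+12)\pmod{17}.
\end{align*}
Its group contains cycles of lengths $5$, $4$ and $3$, so it is $S_5$.
\end{enumerate}
The four lattices have cusps and their adjoint trace fields are not $\Q$, so they are non-arithmetic.
\end{proof}

\subsection{Curves on Hilbert modular varieties}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Let $d=[k:\Q]$, and realize $\Gamma=\Gamma_{S(x)}$ in $\SL_2(k)$ by \eqref{eq:rational}. Conjugating by $\mathrm{diag}(a,1)$, where $a\in k$ has suitable signs at the real places, we can make all the maps $\phi_\sigma$ holomorphic. The group $\Gamma$ is absolutely irreducible and has integral traces, so its $\mathcal O_k$-span is an order. It therefore preserves an $\mathcal O_k$-lattice $L\subset k^2$.

The map $\tau\mapsto(\phi_\sigma(\tau))_\sigma$ induces a holomorphic map
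$$
\Gamma\backslash\HH\longrightarrow\SL(L)\backslash\HH^d ,
$$
which is algebraic by Borel's extension theorem. One coordinate of its lift is the identity, and the others do not increase distances. Hence the lift is an isometric embedding for the Kobayashi metric, which on $\HH^d$ is the maximum of the hyperbolic metrics of the factors.

Each conjugate of $\Gamma$ is Zariski dense in $\SL_2$. No two conjugates have isomorphic adjoint representations, because the adjoint traces generate $k$. By Goursat's lemma, $\Gamma$ is Zariski dense in $\SL_2^d$. If the curve lay on a proper Shimura subvariety, a finite index subgroup of $\Gamma$ would lie in a proper algebraic subgroup, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} S.~Bronstein and A.~Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem{BIW} M.~Burger, A.~Iozzi and A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010), 517--566.

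\bibitem{CW} P.~Cohen and J.~Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. 56 (1990), 93--110.

\bibitem{Cox} H.~S.~M. Coxeter, \emph{The product of the generators of a finite group generated by reflections}, Duke Math. J. 18 (1951), 765--782.

\bibitem{DPP} M.~Deraux, J.~R. Parker and J.~Paupert, \emph{New non-arithmetic complex hyperbolic lattices II}, arXiv:1611.00330.

\bibitem{DT} B.~Deroin and N.~Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\mathbb R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 1305--1329; arXiv:1604.00330.

\bibitem{DR} M.~Dettweiler and S.~Reiter, \emph{On the middle convolution}, arXiv:math/0305311.

\bibitem{Gol} W.~M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. 93 (1988), 557--607.

\bibitem{Kuc} R.~A. Kucharczyk, \emph{Modular embeddings and rigidity for Fuchsian groups}, Acta Arith. 169 (2015), 77--100.

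\bibitem{LLL} Y.~H.~J. Lam, A.~Landesman and D.~Litt, \emph{Finite braid group orbits on $\mathrm{SL}_2$-character varieties}, arXiv:2308.01376.

\bibitem{MR} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Graduate Texts in Mathematics 219, Springer, 2003.

\bibitem{McM1} C.~T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003), 857--885.

\bibitem{McM2} C.~T. McMullen, \emph{Billiards and Teichm\"uller curves}, Bull. Amer. Math. Soc. 60 (2023), 195--250.

\bibitem{Mol} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006), 327--344.

\bibitem{MV} M.~M\"oller and E.~Viehweg, \emph{Kobayashi geodesics in $\mathcal A_g$}, J. Differential Geom. 86 (2010), 355--379.

\bibitem{Rei} S.~Reiter, \emph{Halphen's transform and middle convolution}, arXiv:0903.3654.

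\bibitem{Ric} S.~Ricker, \emph{Symmetric Fuchsian quadrilateral groups and modular embeddings}, Q. J. Math. 53 (2002), 75--86.

\bibitem{SSW} P.~Schmutz Schaller and J.~Wolfart, \emph{Semi-arithmetic Fuchsian groups and modular embeddings}, J. London Math. Soc. 61 (2000), 13--24.

\bibitem{Sto} M.~Stover, \emph{Cocompact Fuchsian groups with a modular embedding}, arXiv:2503.12656.

\bibitem{Tak1} K.~Takeuchi, \emph{A characterization of arithmetic Fuchsian groups}, J. Math. Soc. Japan 27 (1975), 600--612.

\bibitem{Tak2} K.~Takeuchi, \emph{Arithmetic Fuchsian groups with signature $(1;e)$}, J. Math. Soc. Japan 35 (1983), 381--407.

\end{thebibliography}

\end{document}
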